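\documentclass[12pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\p}{\mathfrak p}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\begin{abstract}
We show that a cuspidal newform of level $N$ and mean square $1$ on $GL_2$ over a global function field is $O(|N|^{1/6+\epsilon})$ everywhere, unless its Whittaker function is larger than this. In the latter case the Whittaker function determines the sup-norm up to a factor $|N|^\epsilon$. There is no condition on the constant field, the level, or the unitary central character. For squarefree level this improves, for every $q$, a bound of Sawin whose exponent tends to $1/4$ as $q\to\infty$. The proof passes an orbit of a quadratic algebra of small discriminant through each point. In characteristic $2$ the algebra may be inseparable, and we prove a Waldspurger formula for that case.
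\end{abstract}

\title[Quadratic algebras and sup-norms]{Quadratic algebras and the sup-norm problem: newforms on $GL_2$ of arbitrary level over any function field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

In its level aspect, the sup-norm problem asks how far the maximum of a newform can exceed its typical size as the level grows. We prove the following answer over function fields. Here $\|f\|_2$ is taken with respect to the probability measure, $W_f$ is the Whittaker function of $f$, and $|N|=q^{\deg N}$.

\begin{theorem}\label{main}
Let $F$ be a global function field with constant field $\mathbb F_q$, and let $f$ be a cuspidal newform on $GL_2(\A_F)$ of level $N=\sum_v c_v[v]$, with unitary central character of conductor $\sum_v c'_v[v]$. Then
\[ \|W_f\|_\infty\le \|f\|_\infty\ll_{F,\epsilon}|N|^\epsilon\left(\|W_f\|_\infty+|N|^{1/6}\|f\|_2\right). \]
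Moreover:
\begin{enumerate}
\item If $c'_v\le\lceil c_v/2\rceil$ for all $v$, in particular if $N$ is squarefree or the central character is trivial, then
\[ \|f\|_\infty\ll_{F,\epsilon}|N|^{1/6+\epsilon}\|f\|_2. \]
\item If $c_v'=c_v\neq1$ for all $v$, and $N_0=\sum_v\lfloor c_v/2\rfloor[v]$, then
\[ \|f\|_\infty=|N_0|^{1/2}|N|^{o(1)}\|f\|_2. \]
\end{enumerate}
\end{theorem}

Definitions are collected in Subsection \ref{notation}.

The closest earlier result is \cite[Theorem 1.1]{Sawin}. For $F=\mathbb F_q(T)$ and $N$ squarefree, and under a condition on the central character, Sawin proves $\|f\|_\infty\ll|N|^{\theta_q+\epsilon}\|f\|_2$ with
\[ \theta_q=\log_q\frac{2\sqrt q+2}{\sqrt{2\sqrt q+1}}. \]
This exponent is below the local exponent $1/2$ when $q>9$. It always exceeds $1/4$, which is its limit as $q\to\infty$. Theorem \ref{main} replaces it by $1/6$ for every $q$, including $q=2$, and removes the conditions on the curve and the character. In the two normalizations of \cite{Sawin}, part (1) reads $\|f\|_\infty\ll|N|^{1/6+\epsilon}$ for Whittaker normalized $f$, and $\|f\|_\infty\ll|N|^{-1/3+\epsilon}$ for $L^2$-normalized $f$.

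Over $\mathbb Q$, for squarefree level, Harcos and Templier \cite{HT} reached the exponent $1/3$ by amplification, and Khayutin, Nelson and Steiner \cite{KNS} reached $1/4$ through a fourth moment. The latter authors expect their method to give $1/4$ over function fields too. For powers of a fixed prime, Hu and Saha \cite{HS} obtained $5/24$ on compact quotients.

The term $\|W_f\|_\infty$ accounts for the large values found by Templier \cite{Templier}, Saha \cite{SahaLarge} and Assing \cite{Assing}. The lower bound in part (2) is the analogue of Templier's. Comtat \cite{Comtat} matched it over $\mathbb Q$ for square levels, assuming the Ramanujan conjecture. Part (2) matches it for all powerful levels.

For squarefree $N$ one expects the exponent $0$; see \cite[Conjecture 1]{SahaLarge} for the statement over $\mathbb Q$. We do not prove this. Our argument bounds one value of $|f|^2$ by a sum over an orbit, and a dimension count suggests that the smallest available orbit through a typical point has about $|N|^{1/3}$ elements.

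\subsection{Short orbits through a given point}

A point $x\in GL_2(\A_F)$ determines a sheaf of Eichler orders in $M_2(F)$. Modulo scalars, this is a vector bundle of rank $3$ and degree $-\deg N$, so it has a line subbundle of degree at least $-\frac13\deg N-O(1)$. The subbundle generates a quadratic algebra $E\subset M_2(F)$.

If $E$ is reduced, the orbit of $x$ under $\A_E^\times$ has at most $|N|^{1/3+\epsilon}$ points. The mean square of $f$ on the orbit is an average of central $L$-values, which the Riemann hypothesis bounds essentially optimally. Discarding all points but $x$ gives the exponent $1/6$. For a separable field $E$, the period formula needed here is Waldspurger's \cite{Wald}, proved over function fields by Chuang and Wei \cite{CW} in odd characteristic and by Qiu \cite{Qiu} in general. In characteristic $2$ we cannot rule out $E=F^{1/2}$. We prove the formula in that case by following Waldspurger's strategy, with a Siegel--Weil formula adapted to the inseparable extension.

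If $E$ contains a nonzero nilpotent, then $x$ is close to a cusp, and the Whittaker expansion there has $O(|N|^{1/3})$ terms. For squarefree $N$ the trivial estimate for this sum suffices. For general $N$ we must show that few terms come near the maximum of $|W_f|$.

Several ingredients have precedents. The link between Lindel\"of bounds and values at a fixed CM point is discussed in \cite{IS,Templier}. For the use of Waldspurger's formula to bound restriction norms, see \cite{SG} and the work of Ali described there. The short vector is the analogue of the endomorphism of degree $O(p^{2/3})$ of a supersingular elliptic curve found by Elkies \cite{Elkies}, and the successive minima of the same ternary lattice enter the counting arguments of \cite{BM,KNS}. Near the cusps we use the periodicity and Cauchy--Schwarz argument of Saha \cite{SahaHybrid}, after splitting the newvector into localized vectors in the spirit of \cite{Nelson,HNS,HS}.

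\subsection{Notation for newforms and Whittaker functions}\label{notation}

Let $C$ be the curve with function field $F$, let $g_C$ be its genus, and let $\A=\A_F$. At a place $v$ we write $F_v,\OO_v,\p_v,\varpi_v,q_v$ for the completion, its integers, the maximal ideal, a uniformizer and the size of the residue field. We put $\zeta_v(s)=(1-q_v^{-s})^{-1}$. The measure $d^\times y$ gives $\OO_v^\times$ volume $1$. Set
\[ n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad \bar n(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix},\quad a(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix},\quad a'(y)=\begin{pmatrix}1&0\\0&y\end{pmatrix}. \]

Fix a nontrivial character $\psi$ of $\A/F$. Let $\p_v^{-\mathfrak d_v}$ be the largest ideal on which $\psi_v$ is trivial, so $\sum_v\mathfrak d_v\deg v=2g_C-2$. Fix a nonempty finite set $S_F$ of places containing those with $\mathfrak d_v\ne0$ or $q_v<4$. For a finite set $S$ of places, $F_S=\prod_{v\in S}F_v$, $\mathbf K^S=\prod_{v\notin S}GL_2(\OO_v)$, and $L^S$ denotes an $L$-function with the factors in $S$ removed.

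Implied constants may depend on $F$ and $\epsilon$, except in purely local statements, where they are absolute. We often use the divisor bound in the form $\prod_{v\in S}A(1+c_v)\ll_A q^{\epsilon(\deg S+\deg N)}$.

Let $R_v^0\subset M_2(\OO_v)$ be the order of matrices $h$ with $h_{21}\in\p_v^{c_v}$. Let $\Gamma_1(N)$ be the subgroup of $\prod_v(R^0_v)^\times$ defined by $h_{22}\equiv1 \bmod \p_v^{c_v}$. A \emph{cuspidal newform of level $N$} is a nonzero $\Gamma_1(N)$-fixed vector $f$ in a cuspidal automorphic representation $\pi=\otimes\pi_v$ that has no such vector of smaller level. It is a product of local newvectors $f_v$, each unique up to scalars \cite{Casselman}. Let $\omega$ be the central character of $\pi$, assumed unitary. Then $h\in(R_v^0)^\times$ acts on $f_v$ by $\omega(h_{22})$, to be read as $1$ if $c_v=0$.

By the work of Drinfeld and Lafforgue \cite{Lafforgue}, every $\pi_v$ is tempered, and $\pi$ corresponds to an irreducible rank two Weil sheaf $\mathcal F$, pure of weight $0$ and of conductor $N$.

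For $\phi\in\pi$, the norm $\|\phi\|_2$ refers to the invariant probability measure on $PGL_2(F)\backslash PGL_2(\A)$. We put
\[ W_\phi(g)=\int_{\A/F}\phi(n(x)g)\psi(-x)\,dx,\qquad \vol(\A/F)=1. \]
Thus $\|W_\phi\|_\infty\le\|\phi\|_\infty$ and $\phi(g)=\sum_{\xi\in F^\times}W_\phi(a(\xi)g)$.

\subsection{Plan of paper}

Section \ref{periods} expresses the mean square of a cusp form along $\A_E^\times$ in terms of $L$-values, for every reduced $E$. Most of it concerns characteristic $2$. Section \ref{orbits} finds a short orbit through each point and bounds $f$ there when $E$ is reduced. Section \ref{local} studies the local Whittaker newvector. Section \ref{conclusion} uses this to handle nonreduced $E$ and finishes the proof. The appendix contains the estimates for $L$-values.

\section{Periods of reduced quadratic algebras}\label{periods}

In this section we prove one formula, Proposition \ref{period}, for all reduced two-dimensional subalgebras $E$ of $B=M_2(F)$. Such an algebra is $F\times F$, a separable field, or, in characteristic $2$, the field $F^{1/2}$. The first two cases follow from known results. The third requires Lemmas \ref{lift} and \ref{SW}.

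Put $T(F)=E^\times/F^\times$, $T_v=E_v^\times/F_v^\times$, $T(\A)=\A_E^\times/\A^\times$ and $[T]=T(\A)/T(F)$. Let $T_v^0$ be the image in $T_v$ of the units of the maximal order $\OO_{E_v}$, and normalize $dt$ by $\vol(T_v^0)=1$. Let $\OO_E$ be the integral closure of $\OO_C$ in $E$, and put $\delta(E)=-\deg(\OO_E/\OO_C)$. This is half the degree of the discriminant if $E$ is separable, and is $1-g_C$ otherwise.

Let $\mathcal X$ be the set of unitary characters of $\A_E^\times/E^\times$ extending $\omega$, with the measure dual to $dt$. Let $\mathcal X^S$ be the subset of characters unramified outside $S$. For separable $E$, with quadratic character $\eta$, put
\[ \mathcal G_\chi=\mathcal F\otimes\operatorname{Ind}_E^F\bar\chi,\qquad \lambda_v=L(1,\eta_v)/\zeta_v(2). \]
For inseparable $E$, squaring is an isomorphism $\A_E\to\A$ carrying $E$ to $F$. We then put $\chi'(y)=\chi(\sqrt y)$, so that $\chi'^2=\omega$, and
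\[ \mathcal G_\chi=\mathcal F\otimes\bar\chi',\qquad\lambda_v=1/\zeta_v(2). \]
For a nonzero $\phi=\otimes\phi_v\in\pi$ define
\[ \Phi_v(t)=\frac{\langle\pi_v(t)\phi_v,\phi_v\rangle}{\langle\phi_v,\phi_v\rangle},\qquad\alpha_v(\chi)=\int_{T_v}\Phi_v(t)\bar\chi(t)\,dt. \]
The integral converges absolutely because $\pi_v$ is tempered. It is nonnegative because $\Phi_v\bar\chi$ is positive definite.

\begin{proposition}\label{period}
Let $S\supset S_F$ be a finite set of places which, if $E$ is separable, contains those ramified in $E$. Suppose that for each $v\notin S$ the vector $\phi_v$ is fixed by the units of a maximal order of $M_2(F_v)$ containing $\OO_{E_v}$. Then
\begin{equation}\label{eq-period}
\int_{[T]}|\phi(t)|^2dt=\kappa\,q^{\delta(E)}\|\phi\|_2^2\int_{\mathcal X^S}\frac{L^S(1/2,\mathcal G_\chi)}{L^S(1,\ad\mathcal F)}\prod_{v\in S}\lambda_v\alpha_v(\chi)\,d\chi,
\end{equation}
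where $\kappa>0$ is bounded in terms of $F$ alone.
\end{proposition}

We first note that the right side does not change when $S$ is enlarged. Indeed, for $v\notin S$ we have $\alpha_v(\chi)=0$ if $\chi_v$ is ramified, and otherwise
\[ \lambda_v\alpha_v(\chi)=L_v(1/2,\mathcal G_\chi)/L_v(1,\ad\mathcal F). \]
For separable $E$ this is the usual unramified computation \cite{Wald}. For inseparable $E$, the group $T_v/T_v^0$ has order two and is generated by $\sqrt{\varpi_v}$, an element of the maximal order with determinant $\varpi_v$. Let $\tau^{\pm1}$ be the Satake parameters of $\pi_v\otimes\bar\chi'_v$, and let $u=q_v^{-1/2}$. Then $\alpha_v(\chi)=1+u(\tau+\tau^{-1})/(1+u^2)$, and both sides equal $(1-u^2)(1+\tau u)(1+u/\tau)$.

We may therefore assume that $\phi$ is fixed by $\mathbf K^S$ and that $E_v\cap M_2(\OO_v)=\OO_{E_v}$ for $v\notin S$.

\begin{proof}[Proof of Proposition \ref{period} for separable $E$]
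By Plancherel, it suffices to show that $|\int_{[T]}\phi\bar\chi\,dt|^2$ is $\kappa q^{\delta(E)}\|\phi\|_2^2$ times the integrand in \eqref{eq-period}. For a field $E$, Waldspurger's formula \cite[Theorem 1.2.3]{Qiu} states that
\[ \Bigl|\int_{[T]}\phi\bar\chi\,d^*t\Bigr|^2=(\phi,\phi)\frac{\zeta_F(2)L(\frac12,\pi_E\otimes\bar\chi)}{2L(1,\pi,\ad)}\prod_v\frac{\lambda_vL_v(1,\pi,\ad)}{L_v(\frac12,\pi_E\otimes\bar\chi)}\int_{T_v}\Phi_v\bar\chi\,d^*t_v. \]
Here $(\phi,\phi)$ is the Petersson pairing, a fixed multiple of $\|\phi\|_2^2$, and $d^*t$ is the Tamagawa measure, for which $[T]$ has volume $2L(1,\eta)$. It equals $\kappa_1q^{-\delta(E)}dt$ with $\kappa_1\asymp_F1$. This gives the claim.

If $E=F\times F$, conjugate by $GL_2(F)$ to make it diagonal, enlarge $S$ again, and write $\chi=(\chi_1,\chi_2)$. Hecke's integral \cite[\S11]{JL} gives
\[ \int_{[T]}\phi\bar\chi\,dt=L^S(1/2,\mathcal F\otimes\bar\chi_1)\int_{F_S^\times}W_\phi(a(y))\bar\chi_1(y)\,d^\times y. \]
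The first factor has squared absolute value $L^S(1/2,\mathcal G_\chi)$. The second has squared absolute value $\prod_{v\in S}\alpha_v(\chi)\int_{F_S^\times}|W_\phi(a(y))|^2d^\times y$. Now apply \eqref{RS}.
\end{proof}

For the rest of this section $F$ has characteristic $2$ and $E\cong F^{1/2}$. In particular $\psi$ is real, and there are no signs to track. Additive measures are self-dual, $SL_2(\OO_v)$ has volume $1$, and $U\subset P$ are the upper unipotent and upper triangular subgroups of $SL_2$. Let $(b,b')$ be the bilinear form on $B$ attached to the quadratic form $\det$, and let $\mathsf w=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$.

The Weil representation of $SL_2(\A)$ on Schwartz--Bruhat functions $\Psi$ on $M_2(\A)$ is given by
\[ r(n(x))\Psi(b)=\psi(x\det b)\Psi(b),\quad r(\diag(y,y^{-1}))\Psi(b)=|y|^2\Psi(yb),\quad r(\mathsf w)\Psi=\widehat\Psi, \]
the Fourier transform being taken with respect to $\psi((b,b'))$. Writing matrices as pairs of columns, put
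\[ \widetilde\Psi(b_1,\xi)=\int_{\A^2}\Psi(b_1,b_2)\psi(\det(\xi,b_2))\,db_2. \]
On each generator one checks that $r(g)$ becomes $\widetilde\Psi(b)\mapsto\widetilde\Psi(bg)$. By Poisson summation, $\sum_{b\in B}\Psi(b)=\sum_{b\in B}\widetilde\Psi(b)$.

For $h=(h_1,h_2)\in GL_2(\A)^2$ put $\nu=\det h_1/\det h_2$ and $h\Psi(b)=|\nu|^{-1}\Psi(h_1^{-1}bh_2)$. Another check on generators gives
\begin{equation}\label{commute}
h\,r(g)=r\bigl(a'(\nu)ga'(\nu)^{-1}\bigr)\,h.
\end{equation}
By a change of variables, the transform of $h\Psi$ at $b$ is
\begin{equation}\label{transforms}
\widetilde\Psi(h_1^{-1}ba'(\nu)),\qquad\psi(x\det b)\widetilde\Psi(b),\qquad|y|\widetilde\Psi(a'(y)b)
\end{equation}
for $h=(h_1,1)$, $(1,n(x))$ and $(a(y),a(y))$ respectively.

A form $\varphi\in\pi$ has compact support on $[SL_2]=SL_2(F)\backslash SL_2(\A)$, by \cite[\S10]{JL}. Its integral there is zero, since $\pi$ has no nonzero $SL_2(\A)$-invariant functional. Its Shimizu lift \cite{Shimizu} is
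\[ \Theta_{\Psi,\varphi}(h)=\int_{[SL_2]}\sum_{b\in B}r(g)(h\Psi)(b)\,\varphi(ga'(\nu))\,dg. \]
Right translation by $h$ replaces $(\Psi,\varphi)$ by $(h\Psi,\pi(a'(\nu))\varphi)$. The next lemma is familiar in other characteristics, and we include a proof valid here.

\begin{lemma}\label{lift}
Let $\varphi$ run over $\pi^{\mathbf K^S}$, and let $\Psi$ run over the functions $\Psi_S\otimes\bigotimes_{v\notin S}1_{M_2(\OO_v)}$. Then the lifts $\Theta_{\Psi,\varphi}$ span $\pi^{\mathbf K^S}\otimes\bar\pi^{\mathbf K^S}$. If $\mathcal W$ is the Whittaker function of $\Theta_{\Psi,\varphi}$ in both variables, then for $t\in GL_2(F_S)$,
\begin{equation}\label{coefficient}
\int_{F_S^\times}\mathcal W(a(y)t,a(y))\frac{dy}{|y|}=\int_{U(F_S)\backslash SL_2(F_S)}r(g)\Psi_S(t^{-1})\,W_\varphi(a'(\det t)g)\,dg.
\end{equation}
\end{lemma}

\begin{proof}
For any $\Psi$ and $\varphi$, write the sum over $b$ in terms of $\widetilde\Psi$ and unfold. The term $b=0$ contributes nothing. Neither do the matrices of rank one, by cuspidality, as their stabilizers are conjugates of $U$. The remaining orbits are represented by the $a'(m)$. By \eqref{transforms} and a change of variables,
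\begin{equation}\label{unfold}
\Theta_{\Psi,\varphi}(h_1,1)=\sum_{m\in F^\times}\int_{SL_2(\A)}\widetilde\Psi(a'(m)g)\,\varphi(h_1a'(m)g)\,dg.
\end{equation}
This is a finite combination of right translates of $\varphi$. So every lift lies in $\pi$ as a function of $h_1$, for each $h_2$.

The adjugate $b\mapsto b^*$ preserves $\det$, so it commutes with $r$. With $\Psi^*(b)=\Psi(b^*)$ we get
\[ \Theta_{\Psi,\varphi}(h_1,h_2)=\Theta_{\Psi^*,\varphi}(h_2/\det h_2,\ h_1/\det h_1). \]
Hence every lift lies in $\pi\otimes\omega^{-1}=\bar\pi$ as a function of $h_2$. The lifts in the statement are smooth and fixed by $\mathbf K^S\times\mathbf K^S$, so by admissibility they lie in $\pi^{\mathbf K^S}\otimes\bar\pi^{\mathbf K^S}$.

By \eqref{transforms}, taking the Whittaker coefficient in $h_2$ selects $m=1$ in \eqref{unfold}. It follows that for $y\in F_S^\times$,
\[ \mathcal W(a(y),a(y))=|y|\int_{SL_2(F_S)}\widetilde\Psi_S(a'(y)g)W_\varphi(g)\,dg. \]
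This is nonzero for suitable $\Psi_S$ and $\varphi$. The span of the lifts is stable under $GL_2(F_S)^2$, so the first claim follows from irreducibility.

Integrating the last formula against $dy/|y|$ gives
\[ \int_{U(F_S)\backslash SL_2(F_S)}W_\varphi(g)\iint\widetilde\Psi_S\left(\begin{pmatrix}1&x\\0&y\end{pmatrix}g\right)\psi(x)\,dx\,dy\,dg. \]
The inner double integral is $r(g)\Psi_S(1)$, by Fourier inversion. For absolute convergence, work at one place and take $g=\diag(z,z^{-1})k$ with $k\in SL_2(\OO_v)$. The inner integral of absolute values is $O(|z|^2)$ and vanishes for large $|z|$. The measure is a multiple of $|z|^{-2}d^\times z\,dk$, and $W_\varphi(g)=O(|z|^{1-\epsilon})$ by temperedness.

This proves \eqref{coefficient} for $t=1$. For general $t$, translate by $(t,1)$ and substitute $a'(\nu)ga'(\nu)^{-1}$ for $g$, using \eqref{commute}. The Jacobian $|\nu|$ cancels the factor $|\nu|^{-1}$ in $(t,1)\Psi$.
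\end{proof}

Define $H$ on $GL_2(\A)$ by $H(n(x)\diag(y_1,y_2)k)=|y_1/y_2|$ for $k\in\prod_vGL_2(\OO_v)$. Put
\[ \theta(g)=\sum_{e\in E}r(g)\Psi(e),\qquad J(s,g)=\sum_{\gamma\in P(F)\backslash SL_2(F)}\theta(\gamma g)H(\gamma g)^s. \]
The function $\theta$ is left $P(F)$-invariant and is $O_\Psi(1+H(g))$, so $J$ converges for large $\operatorname{Re}s$. The following is our Siegel--Weil formula.

\begin{lemma}\label{SW}
The function $Z(s)=\int_{[SL_2]}J(s,g)\varphi(g)\,dg$ extends to an entire function, and
\[ Z(0)=\frac2{\vol[T]}\int_{[T]}\Theta_{\Psi,\varphi}(t,t)\,dt. \]
\end{lemma}

\begin{proof}
Let $I(g)$ be the mean of $\sum_{b\in B}r(g)\Psi(t^{-1}bt)$ over the compact group $[T]$. For $m\in F^\times$, let $I_m(g)=\int_{\A/F}I(n(x)g)\psi(mx)\,dx$, and define $J_m(s,g)$ likewise. We claim it suffices to show that $J_m(s,g)$ is entire and $J_m(0,g)=2I_m(g)$.

To see this, take a compact open subgroup $\mathbf K'$ fixing $\Psi$, $\varphi$ and $H$. The Fourier coefficients, for varying $m$ and $g$, are finitely supported functionals on the functions on the discrete set $[SL_2]/\mathbf K'$. A function killed by all of them is left invariant under $U(\A)$ and $\mathsf w$, hence constant. They therefore span all finitely supported functionals that kill the constants. Integration against $\varphi$ is such a functional, which proves the claim.

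Fix $g$ and $m$, and put $\Psi'=r(g)\Psi$. For $e\in E$ we have $\det e=e^2$, which is additive, so $E^\perp=E$. Identify $F^2$ with $E$ as an $E$-module. Then $B=E\oplus B_0$, where $B_0=\{\beta:\beta(1)=0\}$. For $\beta\in B_0$ the map
\[ p_\beta:\A_E\to\A,\qquad p_\beta(e)=\det(\beta+e)=e^2+(\beta,e) \]
is additive. Give $\A_E/E$ volume $1$. The Bruhat decomposition, and Poisson summation applied to $\theta(\mathsf wn(x)g)$, give
\begin{multline*}
J_m(s,g)=\Psi'(\sqrt m)H(g)^s\\+\sum_{\beta\in B_0}\int_\A\left(\int_{\A_E}\Psi'(\beta+e)\psi(xp_\beta(e))\,de\right)\psi(mx)H(\mathsf wn(x)g)^s\,dx.
\end{multline*}
Only finitely many $\beta$ contribute.

The characters of $\A_E/E$ are $e\mapsto\psi(ye^2)$ with $y\in F$. So $\psi((\beta,e))=\psi(y_\beta e^2)$ for some $y_\beta\in F$, which is nonzero if $\beta\neq0$. Replacing $e$ by $xe$, we find
\begin{equation}\label{dual}
\psi(xp_\beta(e))=\psi\bigl((x+y_\beta x^2)e^2\bigr).
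\end{equation}
The map $x\mapsto x+y_\beta x^2$ is proper on $\A$, so the inner integral above is a Schwartz--Bruhat function of $x$. Hence $J_m$ is entire. It also follows that $p_\beta$ pushes $\Psi'(\beta+e)\,de$ forward to $\rho_\beta(y)\,dy$ for a Schwartz--Bruhat function $\rho_\beta$. The same holds with the indicator function of any compact open subgroup in place of $\Psi'(\beta+e)$, so $p_\beta$ is an open map. By Fourier inversion, and since $\rho_0(m)=\Psi'(\sqrt m)$,
\begin{equation}\label{Jzero}
J_m(0,g)=2\Psi'(\sqrt m)+\sum_{\beta\ne0}\rho_\beta(m).
\end{equation}

Let $\beta\neq0$, let $V$ be the kernel of $p_\beta$, and let $\Lambda=p_\beta(\A_E)$. The conic $e^2+(\beta,e)z+mz^2=0$ is smooth and has no rational point with $z=0$. So the Hasse principle for conics gives $\Lambda\cap F=p_\beta(E)$. By \eqref{dual}, the annihilator of $\Lambda+F$ is $\{0,y_\beta^{-1}\}$, so $\Lambda/p_\beta(E)$ has volume $1/2$. Thus $V(\A)/V(F)$ has volume $2$ for the fibre measure $de/dy$. Consequently $\rho_\beta(m)$ is twice the mean over $u\in V(\A)/V(F)$ of
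\[ \sum_{e\in E,\ p_\beta(e)=m}\Psi'(\beta+e+u). \]
This includes the case $m\notin\Lambda$, where both quantities vanish.

Finally, $t^{-1}\beta t-\beta$ is orthogonal to $E$, so it lies in $\A_E$. Evaluating it at $1$ gives
\[ t^{-1}(\beta+e)t=\beta+e+\beta(t)/t. \]
Thus $t\mapsto\beta(t)/t$ is a homomorphism $T(\A)\to V(\A)$. It is surjective at each place, because $\det(\beta+u)=0$ means that $\beta(t)=ut$ for some $t\ne0$. The induced map $[T]\to V(\A)/V(F)$ has compact dense image, so it is onto and preserves probability Haar measure. Therefore the matrices $b\in\beta+E$ contribute $\rho_\beta(m)/2$ to $I_m(g)$. The matrices $b\in E$ contribute $\Psi'(\sqrt m)$. Comparison with \eqref{Jzero} gives $J_m(0,g)=2I_m(g)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{period} for inseparable $E$]
Take $\Psi$ and $\varphi$ as in Lemma \ref{lift}, and unfold $Z(s)$ for large $\operatorname{Re}s$. The term $e=0$ vanishes by cuspidality. The diagonal subgroup of $P(F)$ acts on the other terms by scaling. Writing $t=e^{-1}$, we get $Z(s)=\sum_{t\in T(F)}M(s,t)$, where
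\[ M(s,t)=\int_{U(\A)\backslash SL_2(\A)}r(g)\Psi(t^{-1})\,W_\varphi(a'(t^2)g)\,H(a'(t^2)g)^s\,dg. \]
As a function of $t\in\A_E^\times$, this transforms by $\omega$ under $\A^\times$. By \eqref{commute}, it is invariant under an open subgroup that does not depend on $s$. Poisson summation on $[T]$ gives a finite sum
\[ Z(s)=\frac1{\vol[T]}\sum_{\chi\in\mathcal X^S}\int_{T(\A)}M(s,t)\bar\chi(t)\,dt. \]

Now $M=M_S\prod_{v\notin S}M_v$. For $v\notin S$, let $W_v$ be the spherical Whittaker function with $W_v(1)=1$. The Iwasawa decomposition gives
\[ M_v(s,t)=\int_{F_v^\times}1_{\OO_{E_v}}(y/t)\,\omega(t^2/y)\,W_v(a(y^2/t^2))\,|y^2/t^2|^s\,d^\times y. \]
With $e=y/t$ we have $\omega(t^2/y)\bar\chi(t)=\bar\chi'(e^2)$. Taking $e^2\in F_v^\times$ as the new variable,
\[ \int_{T_v}M_v(s,t)\bar\chi(t)\,dt=\int_{F_v^\times}W_v(a(y))\bar\chi'(y)|y|^s\,d^\times y=L_v(s+1/2,\mathcal G_\chi). \]
The same calculation with absolute values justifies the preceding steps for large $\operatorname{Re}s$.

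By the estimate in the proof of Lemma \ref{lift}, $M_S(s,t)$ is holomorphic for $\operatorname{Re}s>-1/2$. At $s=0$ it is given by \eqref{coefficient}. Since $T_S=\prod_{v\in S}T_v$ is compact, Lemma \ref{SW} yields
\[ 2\int_{[T]}\Theta(t,t)\,dt=\sum_{\chi\in\mathcal X^S}L^S(1/2,\mathcal G_\chi)\int_{T_S}\int_{F_S^\times}\mathcal W(a(y)t,a(y))\bar\chi(t)\frac{dy}{|y|}\,dt. \]
Both sides are linear in $\Theta$, so by Lemma \ref{lift} we may take $\Theta=\phi\otimes\bar\phi$. The measure $dy/|y|$ is $\prod_{v\in S}\zeta_v(1)^{-1}d^\times y$ times a constant depending only on $F$, and $\vol[T]$ and $\delta(E)$ also depend only on $F$. So \eqref{RS} turns this identity into \eqref{eq-period}.
\end{proof}

\section{Bounding the mass of a short orbit}\label{orbits}

We now fix $x\in GL_2(\A)$. Lemma \ref{short} finds a quadratic algebra of small height at $x$, and Lemma \ref{reduced} bounds $f(x)$ in terms of the height when the algebra is reduced.

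Put $\phi=\pi(x)f$, so that $f(x)=\phi(1)$, and put $R_v=x_vR_v^0x_v^{-1}$. Then $\phi$ is an eigenvector of $\prod_vR_v^\times$. The $R_v$ are the completed stalks of a sheaf of orders $\mathcal R$ on $C$ with generic fibre $B$. It has colength $\deg N$ in the endomorphism sheaf of a rank two bundle, so $\deg\mathcal R=-\deg N$.

\begin{definition}
The \emph{height} of a two-dimensional subalgebra $E\subset B$ is
\[ d(E)=-\deg\bigl((\mathcal R\cap E)/\OO_C\bigr). \]
\end{definition}

\begin{lemma}\label{short}
There is an $E$ with $d(E)\le\frac13\deg N+g_C$.
\end{lemma}

\begin{proof}
The sheaf $\mathcal Q=\mathcal R/\OO_C$ is a vector bundle of rank $3$ and degree $-\deg N$. A curve over a finite field has line bundles of every degree. Take one, $\mathcal L$, of degree $\lfloor\frac13\deg N\rfloor+g_C$. The Euler characteristic of $\mathcal Q\otimes\mathcal L$ is $3\lfloor\frac13\deg N\rfloor+3-\deg N>0$, so $\mathcal L^{-1}$ embeds in $\mathcal Q$. Let $E\subset B$ be the inverse image of its generic fibre. This is a subalgebra by Cayley--Hamilton, and $(\mathcal R\cap E)/\OO_C$ is the saturation of $\mathcal L^{-1}$.
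\end{proof}

\begin{lemma}\label{decay}
If $E$ is reduced, then $\sum_{t\in T_v/T_v^0}\sup_{tT_v^0}|\Phi_v|\ll1+c_v$.
\end{lemma}

\begin{proof}
If $E_v$ is a field, there are at most two terms. Otherwise $T_v/T_v^0\cong\mathbb Z$, and an element of class $k$ moves each vertex of the Bruhat--Tits tree by at least $|k|$. The translates of $\phi_v$ by $x_vGL_2(\OO_v)x_v^{-1}$ span a space of dimension at most $2q_v^{c_v}$. The bound of \cite[Theorem 2]{CHH} for tempered representations then gives $|\Phi_v(t)|\le2q_v^{c_v}(1+n)q_v^{-n/2}$, where $n$ is the distance by which $t$ moves the vertex fixed by this group. So the sum is $\ll\sum_k\min(1,q_v^{c_v-|k|/4})\ll1+c_v$.
\end{proof}

\begin{lemma}\label{reduced}
If $E$ is reduced and $d(E)\le\deg N+g_C$, then
\[ |f(x)|\ll|N|^\epsilon q^{d(E)/2}\|f\|_2. \]
\end{lemma}

\begin{proof}
Write $R_v\cap E_v=\OO_v+\varpi_v^{k_v}\OO_{E_v}$, so that $d(E)=\delta(E)+\sum_vk_v\deg v$. Let $S$ consist of $S_F$, the places with $c_v+k_v>0$, and, for separable $E$, the ramified places. Then $\deg S\ll1+\deg N$, and Proposition \ref{period} applies.

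If $\alpha_v(\chi)\ne0$, then $\chi_v$ is trivial on $1+\varpi_v^{c_v+k_v+1}\OO_{E_v}$, because that group fixes $\phi_v$. By the conductor formula for induced representations, the Swan conductor of $\mathcal G_\chi$ therefore has degree $\ll1+\deg N$ for every $\chi$ contributing to \eqref{eq-period}. Lemma \ref{Lvalues} and the positivity of the $\alpha_v$ give
\[ \int_{[T]}|\phi|^2dt\ll|N|^\epsilon q^{\delta(E)}\|f\|_2^2\int_{\mathcal X^S}\prod_{v\in S}\alpha_v(\chi)\,d\chi. \]
By Poisson summation, the last integral is the sum of $\prod_v\Phi_v(\gamma)$ over those $\gamma\in T(F)$ that lie in $T_v^0$ for all $v\notin S$.

The group $\Gamma=T(F)\cap\prod_vT_v^0$ has order $O(1)$. Indeed, its elements are represented by functions whose divisors come from $C$. The class of such a divisor in $\operatorname{Pic}C$ is $2$-torsion, as one sees by taking norms, and it determines the element up to a constant of $E$. So Lemma \ref{decay} bounds the sum over $\gamma$ by $|\Gamma|\prod_{v\in S}O(1+c_v)\ll|N|^\epsilon$. Hence
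\[ \int_{[T]}|\phi|^2dt\ll|N|^\epsilon q^{\delta(E)}\|f\|_2^2. \]

On the other hand, $|\phi|$ equals $|f(x)|$ on $\prod_v(R_v\cap E_v)^\times$. The image of the factor at $v$ has index at most $2q_v^{k_v}$ in $T_v^0$, and index $1$ if $v\notin S$. Thus
\[ \int_{[T]}|\phi|^2dt\ge|\Gamma|^{-1}2^{-\#S}q^{\delta(E)-d(E)}|f(x)|^2. \]
Comparing the two estimates proves the lemma.
\end{proof}

\section{Majorizing the local Whittaker newvector}\label{local}

The goal of this section is Lemma \ref{majorant}, which says that the local Whittaker newvector can be large only on a few small residue classes. The main step is Lemma \ref{pieces}, which uses the uniqueness of the newvector and no classification of representations. Conductor exponent $2$ needs the separate argument of Lemma \ref{depthzero}.

Fix $v$, drop it from the notation, and write $Q=q_v$. Let $\mathcal U_0=\OO^\times$ and $\mathcal U_m=1+\p^m$ for $m\geq1$. Realize $\pi$ in its Whittaker model, with invariant norm given by $\int|W(a(y))|^2d^\times y$, and let $W$ be the newvector of norm $1$. For $x\in GL_2(F_v)$, define the integer $w$ by
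\[ n(z)\in xR^0x^{-1}\iff z\in\p^w. \]
For any vector $W'$ put $K_{W'}(y)=W'(a(\varpi^{-w-\mathfrak d}y)x)$, and let $K=K_W$. In this section $dy$ gives $\OO$ volume $1$.

\begin{definition}\label{def-majorant}
A \emph{majorant} is a function $u:F_v\to\mathbb R_{\ge0}$ such that, for some integers $e$ and $e'$, it is supported on one coset of $\p^e$, is invariant under translation by $\p^{e'}$, and satisfies
\[ \int u^2dy\le A\,Q^e\min(1,Q^{c/3-e'}). \]
Here $A$ is a sufficiently large absolute constant.
\end{definition}

By rescaling $\psi$ we may assume $\mathfrak d=0$. Multiplying $x$ on the left by an upper triangular matrix, or on the right by $(R^0)^\times$, changes $|K|$ only by multiplying its argument by a unit. We may therefore assume $x=\bar n(\varpi^l)$ with $0\le l\le c$. Then $w=\max(0,c-2l)$. Put
\[ m=\min(l,c-l),\qquad m'=\min(m,c-c'). \]
We use the matrices
\[ \mathbf n(z)=x^{-1}n(\varpi^wz)x=\begin{pmatrix}1+\varpi^{c-m}z&\varpi^wz\\-\varpi^{w+2l}z&1-\varpi^{c-m}z\end{pmatrix} \]
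and, for a unit $z$,
\[ \mathbf a(z)=\begin{pmatrix}z&0\\(1-z)\varpi^{c-m}&1\end{pmatrix}\ \text{ if }2l\ge c,\qquad\mathbf a(z)=\begin{pmatrix}z&(z-1)\varpi^{-m}\\0&1\end{pmatrix}\ \text{ if }2l<c. \]
The matrix $x\mathbf a(z)x^{-1}$ is upper triangular with diagonal $(z,1)$ or $(1,z)$. Hence
\begin{equation}\label{actions}
K_{\mathbf n(z)W'}(y)=\psi(yz)K_{W'}(y),\qquad|K_{\mathbf a(z)W'}(y)|=|K_{W'}(z^{\pm1}y)|.
\end{equation}

\begin{lemma}\label{support}
The function $|K|$ is invariant under $\mathcal U_m$ and is supported on one coset of $\OO$. This coset is $\OO$ if $m'=m$, and otherwise consists of elements of valuation $m'-m$.
\end{lemma}

\begin{proof}
For $z\in\mathcal U_m$ we have $\mathbf a(z)\in(R^0)^\times$. For $z\in\OO$ we have $\mathbf n(z)W=\omega(1-\varpi^{c-m}z)W$, and $\p^{m-m'}$ is the largest ideal of $\OO$ on which this character is trivial. Apply \eqref{actions}.
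\end{proof}

\begin{lemma}\label{pieces}
Suppose $m'\ge2$, and put $j=\lfloor m'/2\rfloor$ and $G=(\OO/\p^j)^\times$. There are $y_0\in F_v$ and a function $P(t)=\alpha t+\beta/t$, with $\alpha,\beta\in\OO$ not both in $\p$, such that $K=\sum_{t\in G}K_t$, where:
\begin{enumerate}
\item $\int|K_t|^2d^\times y=1/\#G$;
\item $|K_t|$ is invariant under $\mathcal U_{m-j}$;
\item $K_t$ is supported on $y_0+P(t)+\p^j$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $4j\le2m\le c$ and $c'\le c-2j$. The lattice
\[ \mathfrak J=\begin{pmatrix}\p^j&\p^{-j}\\\p^{c-j}&\p^j\end{pmatrix} \]
satisfies $\mathfrak J^2\subset\varpi^j\mathfrak J$, so $\mathcal H=1+\mathfrak J$ is a group. The off-diagonal entries give a homomorphism from $\mathcal H$ onto $\p^{-j}/\OO\times\p^{c-j}/\p^c$, with kernel $\mathcal H\cap(R^0)^\times$. Since $c'\le c-2j$, the function $\omega(h_{22})$ is a character of $\mathcal H$, and the kernel acts on $W$ through it. So $W$ is an orthogonal sum of vectors $W_{t,t'}$, with $t,t'\in\OO/\p^j$, on which $h\in\mathcal H$ acts by
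\[ \omega(h_{22})\,\psi(th_{12}+t'\varpi^{-c}h_{21}). \]

For a unit $z$, the matrix $a(z)$ normalizes $\mathcal H$ and fixes $W$. It therefore sends $W_{t,t'}$ to $W_{t/z,zt'}$. The sum of the $W_{t,t'}$ over one orbit is fixed by $a(\OO^\times)$, $n(\OO)$ and $\bar n(\p^c)$, so it is a multiple of the newvector. Hence exactly one orbit occurs.

If $t'\in\p$ on this orbit, then $W$ is fixed by $\bar n(\p^{c-1})$. If $t\in\p$, then $a(\varpi)W$ is fixed by $a(\OO^\times)$, $n(\OO)$ and $\bar n(\p^{c-1})$. Since $c'<c$, either case contradicts the minimality of $c$. So the orbit is $\{(t,\beta_0/t):t\in G\}$ for a unit $\beta_0$.

Let $K_t=K_{W_{t,\beta_0/t}}$. Then (1) holds, since these vectors are orthogonal and have equal norms. As $\mathbf a(\mathcal U_{m-j})\subset\mathcal H$, (2) follows from \eqref{actions}. Also $\mathbf n(\p^{-j})\subset\mathcal H$, and we can write the character $\omega(1-\varpi^{c-m}z)$ of $\p^{-j}$ as $\psi(y_0z)$. This gives (3), with $\alpha=\varpi^w$ and $\beta=-\beta_0\varpi^{w+2l-c}$. One of these is a unit.
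\end{proof}

\begin{lemma}\label{fibres}
The group $G$ can be partitioned into at most $j+2$ sets $Y$, each with an integer $0\le r\le j/2$ such that $P:Y\to\OO/\p^j$ is at most $2Q^r$-to-one, $P$ is constant modulo $\p^r$ on $Y$, and $\#Y\le2Q^{-\lceil r/2\rceil}\#G$.
\end{lemma}

\begin{proof}
Up to a unit, $P(t+z)-P(t)$ is $z(\alpha tz+\alpha t^2-\beta)$. If $\alpha$ or $\beta$ lies in $\p$, the second factor is a unit. Then $P$ is injective, and we take $Y=G$ and $r=0$.

Otherwise, sort $t$ by $r=\min(v(\alpha t^2-\beta),\lfloor j/2\rfloor)$. The congruence $z(z+\Delta)\equiv0\bmod\p^j$ has at most $2Q^{\min(v(\Delta),\lfloor j/2\rfloor)}$ solutions, which bounds the fibres. For $r=0$ there is nothing more to prove. For $r\geq1$ we have $t^2\equiv\beta/\alpha$ and $P(t)\equiv2\alpha t$ modulo $\p^r$. In odd characteristic, $t$ lies in one of two classes modulo $\p^r$, and we use one set $Y$ for each. In characteristic $2$, it lies in a single class modulo $\p^{\lceil r/2\rceil}$, and $P(t)\equiv0\bmod\p^r$.
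\end{proof}

\begin{lemma}\label{depthzero}
If $c=2$ and $m'=1$, then $\int_{y_1+\p}|K|^2d^\times y\ll Q^{-1}$ for all $y_1\in\OO$.
\end{lemma}

\begin{proof}
Here $l=1$, $w=0$ and $c'\le1$. Up to scalars, $W'=a(\varpi)W$ is the only vector fixed by both $1+\varpi M_2(\OO)$ and $a(\OO^\times)$. So it generates an irreducible representation $\sigma$ of $GL_2(\mathbb F_Q)$. Since $c>1$, there is no nonzero Borel-fixed vector in $\sigma$. We have $K(y)=W'(a(y/\varpi)\bar n(1))$. The integral to be bounded is therefore the squared norm of the projection of $\bar n(1)W'$ to the eigenspace of $n(\mathbb F_Q)$ for some character $\psi'$.

Suppose $\sigma$ is not cuspidal. Then, for some characters $\chi_1,\chi_2$ not both trivial, it embeds in the space of functions $\Omega$ on nonzero row vectors that are homogeneous of degree $\bar\chi_1\chi_2$. The action is $g\Omega(z)=\chi_1(\det g)\Omega(zg)$, and the squared norm is the sum of $|\Omega|^2$ over $\mathbb P^1(\mathbb F_Q)$. The function corresponding to $W'$ satisfies $|\Omega|\le1$ and
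\[ \Omega(z_1,z_2)=\Omega(1,1)\bar\chi_1(z_1)\chi_2(z_2)\quad(z_1z_2\ne0),\qquad|\Omega(1,1)|^2\le(Q-1)^{-1}. \]
The projection has squared norm at most
\[ |\Omega(1,1)|^2+Q^{-1}\Bigl|\sum_{z\in\mathbb F_Q}\Omega(1+z,z)\bar\psi'(z)\Bigr|^2, \]
and this is $O(Q^{-1})$ by Weil's bound.

Suppose $\sigma$ is cuspidal, attached to a regular character $\xi$ of $\mathbb F_{Q^2}^\times$. We use its model on functions on $\mathbb F_Q^\times$ \cite[\S13]{PS}, for a nontrivial additive character $\psi_0$. There $n(z)$ multiplies by $\psi_0(yz)$, $a(z)$ dilates, and the Weyl element has kernel
\[ (y,y')\mapsto\pm Q^{-1}\bar\xi(y')\sum_{z^{Q+1}=yy'}\xi(z)\psi_0(z+z^Q). \]
The vector $W'$ is a constant function. Writing $\bar n(1)=n(1)\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)n(1)$, we see that the absolute value of $\bar n(1)W'$ at $y$ is
\[ \frac1{Q\sqrt{Q-1}}\Bigl|\sum_{z\in\mathbb F_{Q^2}^\times}\bar\xi(z^Q)\psi_0(z+z^Q+z^{Q+1}/y)\Bigr|. \]
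It suffices to bound the sum by $2Q$. It is the sum of the trace function of a rank one sheaf of weight $0$ on a two-dimensional torus. Over $\overline{\mathbb F}_Q$ this sheaf becomes
\[ \mathcal L_1(z_1)\otimes\mathcal L_2(z_2)\otimes\mathcal L_{\psi_0}(z_1+z_2+z_1z_2/y) \]
on $\mathbb G_m^2$, with $\mathcal L_1,\mathcal L_2$ nontrivial Kummer sheaves. Its compactly supported pushforward to the $z_1$-line lies in degree $1$. There it is $\mathcal L_1(z_1)\otimes\mathcal L_2^{-1}(1+z_1/y)\otimes\mathcal L_{\psi_0}(z_1)$, extended by zero from $\mathbb A^1\setminus\{0,-y\}$. This sheaf has only $H^1_c$, of dimension $2$. So the original sheaf has only $H_c^2$, of dimension $2$, and Deligne's theorem \cite{Deligne} gives the bound.
\end{proof}

\begin{lemma}\label{majorant}
We have $K(y)=0$ for $v(y)<-c$. For each integer $i$ there are at most $c+2$ majorants whose sum is at least $Q^{i/2}|K(y)|$ on the shell $v(y)=i$.
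\end{lemma}

\begin{proof}
The first claim follows from Lemma \ref{support}. By the same lemma, we need only consider $i$ with $\min(i,0)=m'-m$. Note that $Q^i\,dy\le d^\times y$ on the shell.

Suppose $m'\ge2$. For each set $Y$ of Lemma \ref{fibres}, let $u$ be $Q^{i/2}\sum_{t\in Y}|K_t|$ on the shell and zero elsewhere. We may take $e=\max(r,i)$ and $e'=i+m-j$, so $e'-e\le m'-j$. At each point at most $2Q^r$ terms are nonzero. Cauchy--Schwarz gives
\[ \int u^2dy\le2Q^r\,\#Y/\#G\le4Q^{\lfloor r/2\rfloor}. \]
Now $\lfloor r/2\rfloor\le e$, and
\[ \lfloor r/2\rfloor+e'-e\le\lfloor m'/8\rfloor+\lceil m'/2\rceil\le2m'/3\le c/3. \]
The middle inequality holds for $2\le m'\le9$ by inspection, and it persists when $m'$ is increased by $8$. So $u$ is a majorant.

If $m=0$, then $|K|$ is constant on the shell. We take $u=Q^{i/2}|K(\varpi^i)|1_{\p^i}$, with $e=e'=i\geq0$ and $\int u^2dy\le1$.

Finally suppose $m\ge1$ and $m'\le1$. Let $u$ be $Q^{i/2}|K|$ on the shell and zero elsewhere, with $e=\max(i,0)$ and $e'=i+m$. Then $e'-e=m'$ and $\int u^2dy\le1$. This is a majorant unless $m'=1$ and $c=2$. In that case Lemma \ref{depthzero} gives $\int u^2dy\ll Q^{-1}$ for $i\ge1$, which suffices. For $i=0$ it gives $|K|\ll1$, since $|K|$ is $\mathcal U_1$-invariant. We then use a constant multiple of $1_\OO$, with $e=e'=0$.
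\end{proof}

\begin{lemma}\label{height}
We have $\|W\|_\infty^2\le Q^{\lfloor c/2\rfloor}$. If $c'=c\ge2$, then $\|W\|_\infty^2\ge\frac12Q^{\lfloor c/2\rfloor}$. If $c'\le\lceil c/2\rceil$, then $\|W\|_\infty^2\ll Q^{c/3}$.
\end{lemma}

\begin{proof}
The volume of $\mathcal U_m$ lies between $Q^{-m}$ and $2Q^{-m}$. So Lemma \ref{support} gives $|K|^2\le Q^m$, and the first claim follows. If $c'=c\geq 2$, take $l=\lfloor c/2\rfloor$. Then $m'=0$ and $K$ is supported on a single coset of $\mathcal U_m$, which gives the second.

If $c'\le\lceil c/2\rceil$, then $m'=m$. For $m\le1$ use $|K|^2\le Q^m$, or Lemma \ref{depthzero} when $m=1$ and $c=2$. For $m\ge2$, Lemma \ref{pieces} gives $|K_t|^2\le2Q^{m-2j}$. By the proof of Lemma \ref{fibres}, at most $2Q^{j/2}$ of the $K_t$ are nonzero at any point. So $|K|^2\le8Q^{\lceil m/2\rceil}\le8Q^{c/3}$.
\end{proof}

\section{Short Whittaker expansions and conclusion}\label{conclusion}

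It remains to treat points whose short algebra is not reduced. We sum the majorants of Section \ref{local} over the Whittaker expansion. A residue class with many terms is handled by Cauchy--Schwarz, and one with few terms by the maximum of $|W_f|$.

\begin{lemma}\label{nonreduced}
In the setting of Section \ref{orbits}, suppose that $E$ is not reduced and $d(E)\le\deg N+g_C$. Then
\[ |f(x)|\ll|N|^\epsilon\left(\|W_f\|_\infty+\bigl(q^{d(E)/2}+|N|^{1/6}\bigr)\|f\|_2\right). \]
\end{lemma}

\begin{proof}
Normalize $\|f\|_2=1$. After multiplying $x$ on the left by an element of $GL_2(F)$, we may assume that $E$ is spanned by $1$ and $n(1)$. Then $d(E)=\sum_vw_v\deg v$, with $w_v$ as in Section \ref{local}. Let $S$ be the union of $S_F$ and the support of $N$.

For $\xi\in F^\times$ put $y_v=\varpi_v^{w_v+\mathfrak d_v}\xi$ and $i_v=v(y_v)$. The product formula gives $\prod_vq_v^{i_v}=X$, where $X=q^{d(E)+2g_C-2}$. For $v\notin S$, the local factor of $W_f(a(\xi)x)$ vanishes if $i_v<0$, and otherwise has size at most $(1+i_v)q_v^{-i_v/2}$.

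If $W_f(a(\xi)x)\ne0$, then $\sum_v(i_v+c_v)[v]$ is an effective divisor of a fixed degree $n\ll1+\deg N$. Hence $\prod_{v\notin S}(1+i_v)\ll|N|^\epsilon$, and Lemma \ref{normalization} gives
\[ |W_f(a(\xi)x)|\ll|N|^\epsilon X^{-1/2}\prod_{v\in S}q_v^{i_v/2}|K_v(y_v)|. \]
The number of tuples $(i_v)_{v\in S}$ that occur is at most $q^{\epsilon' n}\prod_{v\in S}(1-q_v^{-\epsilon'})^{-1}$ for any $\epsilon'>0$, so it is $O(|N|^\epsilon)$.

Apply Lemma \ref{majorant} for each tuple and expand the product. The Whittaker expansion then bounds $|f(x)|$ by $O(|N|^\epsilon)$ times the largest of the sums
\[ \Sigma=\sum_\xi\min\Bigl(\|W_f\|_\infty,\ X^{-1/2}\prod_{v\in S}u_v(y_v)\Bigr). \]
Here each $u_v$ is a majorant, and $\xi$ runs over the elements of $F$ with $y_v\in\OO_v$ for all $v\notin S$.

Let $e_v,e_v'$ be the parameters of $u_v$. Put $D=\prod_{v\in S}q_v^{e_v}$, $D'=\prod_{v\in S}q_v^{e_v'}$ and $\mu=\prod_{v\in S}\int u_v^2\,dy$. By Definition \ref{def-majorant},
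\[ \mu/D\ll|N|^\epsilon,\qquad\mu D'/D\ll|N|^{1/3+\epsilon}. \]
The $\xi$ for which each $y_v$, $v\in S$, lies in a prescribed coset of $\p_v^{e_v}$ form either the empty set or a coset of the space of sections of a line bundle of degree $\log_q(X/D)$. So there are at most $1+qX/D$ of them. The same holds with $e_v'$ and $D'$.

If $X\le D$, then $\Sigma$ has at most $q+1$ nonzero terms, so $\Sigma\ll\|W_f\|_\infty$. If $X>D$, it has $O(X/D)$ nonzero terms. Periodicity gives
\[ \sum_\xi\prod_{v\in S}u_v(y_v)^2\le(1+qX/D')D'\mu\ll(X+D')\mu. \]
By Cauchy--Schwarz,
\[ \Sigma^2\ll X^{-1}\cdot\frac XD\cdot(X+D')\mu\ll|N|^\epsilon\bigl(X+|N|^{1/3}\bigr).\qedhere \]
\end{proof}

We can now assemble the main result.

\begin{proof}[Proof of Theorem \ref{main}]
The inequality $\|W_f\|_\infty\le\|f\|_\infty$ is immediate from the definition of $W_f$. For the upper bound, fix $x$ and take $E$ from Lemma \ref{short}, so that $q^{d(E)/2}\ll|N|^{1/6}$. Apply Lemma \ref{reduced} if $E$ is reduced, and Lemma \ref{nonreduced} if it is not.

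Under the hypothesis of (1), Lemmas \ref{height} and \ref{normalization} give $\|W_f\|_\infty\ll|N|^{1/6+\epsilon}\|f\|_2$, and (1) follows. Under the hypothesis of (2), they give $\|W_f\|_\infty=|N_0|^{1/2}|N|^{o(1)}\|f\|_2$. Since $\lfloor c/2\rfloor\ge c/3$ for $c\ne1$, we have $|N_0|^{1/2}\ge|N|^{1/6}$, and (2) follows.
\end{proof}

\appendix

\section{Standard estimates for $L$-values}

We record the consequences of the Riemann hypothesis and of the Rankin--Selberg method used above. The first is a function field version of Littlewood's deduction of the Lindel\"of hypothesis.

\begin{lemma}\label{Lvalues}
Let $S$ be a nonempty finite set of places, and let $\mathcal G$ be a lisse Weil sheaf on $C\setminus S$, pure of weight $0$ and of rank at most $4$. Suppose that $S$ and the Swan conductor of $\mathcal G$ have degree at most $n$. Then $L^S(1/2,\mathcal G)\ll q^{\epsilon n}$. If $\mathcal G=\ad\mathcal F$, then also $q^{-\epsilon n}\ll L^S(1,\mathcal G)\ll q^{\epsilon n}$.
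\end{lemma}

\begin{proof}
By Deligne's theorem \cite{Deligne} and the Grothendieck--Ogg--Shafarevich formula,
\[ L^S(s,\mathcal G)=\frac{\prod_{i=1}^b(1-z_iq^{1/2-s})}{\prod_j(1-z_j'q^{1-s})}, \]
where $b\ll n$, $|z_i|\le1$, and there are at most four $z_j'$, all of absolute value $1$. The trace formula over $\mathbb F_{q^k}$ gives $\sum_iz_i^k\ll\min(n,q^{k/2})$. So for fixed $0<r<1$,
\[ \Bigl|\sum_i\log|1-rz_i|\Bigr|\ll\sum_{k\ge1}\frac{r^k}k\min(n,q^{k/2})=o(n), \]
by dominated convergence.

For $|z|\le1$ we have $r|1-z|^2\le|1-rz|^2$. The numerator at $s=1/2$ is therefore at most $r^{-b/2}e^{o(n)}$, while each factor of the denominator has size at least $\sqrt q-1$. Taking $r$ close to $1$ proves the first claim.

Taking $r=q^{-1/2}$ shows that the numerator at $s=1$ has size $e^{o(n)}$. If $\mathcal F$ is geometrically irreducible, the denominator for $\ad\mathcal F$ is $1$. Otherwise $\mathcal F$ is geometrically a sum of two distinct characters exchanged by Frobenius, and the denominator is $1+q^{1-s}$. This proves the second claim.
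\end{proof}

The Rankin--Selberg method \cite{Jacquet} (see also \cite[Appendix A]{Sawin}) gives, for $S\supset S_F$ and $\phi\in\pi^{\mathbf K^S}$,
\begin{equation}\label{RS}
\|\phi\|_2^2=\kappa_F\,L^S(1,\ad\mathcal F)\prod_{v\in S}\frac{\zeta_v(2)}{\zeta_v(1)}\int_{F_S^\times}|W_\phi(a(y))|^2\,d^\times y,
\end{equation}
where $\kappa_F>0$ depends only on $F$.

\begin{lemma}\label{normalization}
Let $S$ be the union of $S_F$ and the support of $N$. Normalize the local Whittaker newvector $W_v$ to have norm $1$ for $v\in S$, and by $W_v(1)=1$ for $v\notin S$. Then $W_f=C\prod_vW_v$ with $|C|=|N|^{o(1)}\|f\|_2$, and
\[ \|W_f\|_\infty=|N|^{o(1)}\|f\|_2\prod_{v:\,c_v>0}\|W_v\|_\infty. \]
\end{lemma}

\begin{proof}
The factorization follows from uniqueness of Whittaker models, and the size of $C$ from \eqref{RS} and Lemma \ref{Lvalues}. If $c_v=0$, then $W_v(a(\varpi_v^{i-\mathfrak d_v}))$ vanishes for $i<0$. For $i\geq0$, by temperedness, its size is at most $(1+i)q_v^{-i/2}$ times its size at $i=0$. So $\|W_v\|_\infty=1$ for $v\notin S$, as $q_v\geq4$ there, and $\|W_v\|_\infty\asymp1$ for $v\in S_F$ with $c_v=0$.
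\end{proof}

\end{document}
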